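\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\bH}{\mathbb H}

\begin{document}

\title{\bf Finite-Time Formation of Vacuum for a One-Dimensional Viscous Heat-Conducting Gas with Temperature-Dependent Transport Coefficients and Smooth Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the one-dimensional Navier--Stokes equations of an ideal polytropic gas whose viscosity and heat conductivity are both proportional to $\theta^\alpha$. For every adiabatic exponent, every sufficiently large $\alpha$, and every sufficiently small positive ratio of conductivity to viscosity, we construct smooth data with positive density and temperature whose solution reaches vacuum and zero temperature in finite time. There is no external force. Thus the large-data theorem of Kazhikhov and Shelukhin does not extend to this whole family of transport coefficients. The main step is the construction of a self-similar profile.
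\end{abstract}

\section{Introduction}

This paper deals with the breakdown of smooth solutions for the one-dimensional motion of a viscous heat-conducting gas. In Eulerian coordinates the equations are
\begin{equation}\label{euler}
\begin{aligned}
\rho_t+(\rho u)_y&=0,\\
(\rho u)_t+(\rho u^2+p)_y&=(\mu u_y)_y,\\
c_v\big[(\rho\theta)_t+(\rho u\theta)_y\big]+pu_y&=\mu u_y^2+(\kappa\theta_y)_y .
\end{aligned}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the absolute temperature $\theta$. The gas is ideal and polytropic, so $p=R\rho\theta$ and $c_v=R/(\gamma-1)$ with $R>0$ and $\gamma>1$. The viscosity and the heat conductivity have the form given by Chapman--Enskog theory for inverse power forces \cite{CC}:
\begin{equation}\label{law}
\mu=\bar\mu\theta^\alpha,\qquad \kappa=\bar\kappa\theta^\alpha,\qquad \bar\mu,\bar\kappa>0 .
\end{equation}

We pass to the Lagrangian mass coordinate $x$, put $v=1/\rho$, write $\theta$ for $R\theta$, and rescale $t$ and $x$ by a common constant. This gives
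\begin{equation}\label{ns}
v_t=u_x,\qquad u_t=\sigma_x,\qquad
c\,\theta_t=\sigma u_x+k\Big(\frac{\theta^\alpha\theta_x}{v}\Big)_x,\qquad
\sigma=\frac{\theta^\alpha u_x-\theta}{v},
\end{equation}
where $c=1/(\gamma-1)$ and $k=\bar\kappa/(R\bar\mu)$. We work on $(-L,L)$, $0<L\le\infty$, with
\begin{equation}\label{bc}
(v,u,\theta)|_{t=0}=(v_0,u_0,\theta_0),\qquad
\begin{cases}
u=\theta_x=0\ \text{ at }x=\pm L,& L<\infty,\\
(v,u,\theta)\to(v_*,0,\theta_*)\ \text{ as }|x|\to\infty,& L=\infty .
\end{cases}
\end{equation}

We first recall what is known. For constant coefficients, Kazhikhov and Shelukhin \cite{KS} proved that smooth data of any size with positive density and temperature give a global smooth solution; see \cite{AKM} for the Cauchy problem. Bounds uniform in time on unbounded domains are due to Jiang \cite{Jiang} and Li and Liang \cite{LL}. Hoff and Smoller \cite{HS} showed that vacuum does not form even in weak solutions. If only the conductivity depends on the temperature, global existence persists \cite{Kawohl,JK,PZ,LX}. Liao, Wang and Zhao \cite{LWZ} proved a result of this kind for spherically symmetric flows of a radiative and reactive gas in an exterior domain.

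For temperature-dependent viscosity the theory is much less complete, as emphasized in \cite{JK}. Liu, Yang, Zhao and Zou \cite{LYZZ} obtained global smooth solutions when $\gamma-1$ is small in terms of the data. Wang and Zhao \cite{WZ} treated \eqref{law}, with an additional density-dependent factor, when $|\alpha|$ is small in terms of the data. For $\mu\propto\theta^\alpha$ and $\kappa\propto\theta^\beta$, Wang and Zhang \cite{WaZh} recently allowed $H^1$ data and any $\beta\ge0$, again with small $\alpha$. The preprint \cite{hot} covers $\alpha\ge\frac12$, $\beta\geq 0$, $\alpha+\beta>1$, provided the far-field temperature is sufficiently large. In the other direction, the blow-up theorems known to us either use vacuum in the initial data \cite{Xin} or rely on focusing in higher dimensions \cite{MRRS,BCG}. This leaves the following question: \emph{does every smooth solution of \eqref{ns}, \eqref{bc} with positive initial density and temperature exist globally, whatever the values of $\alpha$, $\gamma$ and $k$?}

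Our main result gives a negative answer, for every $\gamma>1$.

\begin{theorem}\label{main}
For every $\gamma>1$ there is $\alpha_0>3$ with the following property. Suppose that
\begin{itemize}
\item $\alpha\ge\alpha_0$ and $0<k\le\alpha^{-9}$;
\item $0<L\le\infty$, $\ 0<x_0<L/4$, and $v_*,\theta_*>0$.
\end{itemize}
Then there are exponents
\begin{equation}\label{exp}
a\in[1-\alpha^{-2/3},1+\alpha^{-2/3}],\qquad b=a\big(\alpha-\tfrac12\big),\qquad d=a(\alpha-1)-1>0,
\end{equation}
a time $0<T<\infty$, and $C^\infty$ initial data with $v_0,\theta_0>0$, equal to $(v_*,0,\theta_*)$ for $|x|\ge3x_0$, such that the solution of \eqref{ns}, \eqref{bc} is smooth for $0\le t<T$ and satisfies
\begin{equation}\label{rates}
\theta\asymp\big(T-t+\min\{|x|,1\}^{1/b}\big)^{a},\qquad
v\asymp\big(T-t+\min\{|x|,1\}^{1/b}\big)^{-d},\qquad |u|\le C .
\end{equation}
In particular, the density and the temperature at $x=0$ tend to zero as $t\uparrow T$.
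\end{theorem}

\begin{remark}
Since $d<b$, the specific volume stays uniformly integrable near $x=0$. In Eulerian coordinates the vacuum therefore forms at a single point. The density, velocity and temperature remain bounded.
\end{remark}

We now explain the mechanism. The central device of \cite{LWZ}, which goes back to \cite{KS,Jiang}, is to integrate the momentum equation against a cut-off function $\varphi$ with $\varphi(x)=1$:
\[
\int_0^t\sigma(t',x)\,dt'=\int_x^\infty\big(u_0-u(t)\big)\varphi\,dx'-\int_0^t\!\!\int_x^\infty\sigma\varphi'\,dx'dt' .
\]
For constant viscosity one has $\mu(\log v)_t=\sigma+p$. The time integral of the stress then represents $\log v$, and a bound on it keeps the gas away from vacuum. For \eqref{ns}, multiplying the energy equation by $\theta^{\alpha-1}$ gives
\begin{equation}\label{rep}
\frac c\alpha(\theta^\alpha)_t=\sigma+\frac{v\sigma^2}{\theta}+k\theta^{\alpha-1}\Big(\frac{\theta^\alpha\theta_x}{v}\Big)_x .
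\end{equation}
If $k$ is small and the stress is small compared with the pressure, the same time integral represents the \emph{viscosity}. A finite impulse can then bring $\theta^\alpha$ to zero. Physically, an expanding layer cools, loses viscosity, and so expands faster. The proof has three steps.

\begin{itemize}
\item[(i)] In self-similar variables, the $x$-derivative of this representation says that a quantity $E$, defined in \eqref{defs}, is almost conserved. For $\alpha=\infty$, the orbit with $E=0$ is explicit.

\item[(ii)] Viscosity and conduction each produce a rapidly growing mode at spatial infinity. We remove both by a two-parameter shooting argument of Wa\.zewski type \cite{Waz}. The exponent $a$ is thus a nonlinear eigenvalue, as in the breakup of viscous threads \cite{Pap}.

\item[(iii)] We cut off the self-similar solution and correct it to an exact solution. This uses weighted energy estimates, the finiteness of the number of unstable directions, and Brouwer's theorem. The scheme is borrowed from the implosion papers \cite{MRRS,BCG}.
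\end{itemize}

The number $\alpha_0$ is large and we do not compute it. The theorem does not decide the range $\frac12\le\alpha\le1$ between hard spheres and Maxwell molecules, nor the case of Prandtl numbers of order one.

Section 2 derives the identities for self-similar solutions, and Section 3 constructs the profile. Section 4 contains the energy estimates. Section 5 proves Theorem \ref{main}.

\bigbreak
\noindent{\bf Notations:}\quad We write $f\asymp g$ if $f/g$ lies between two positive constants. In Lemmas \ref{inner}--\ref{shoot}, the constants in $C$ and $O(\cdot)$ depend only on $\gamma$, and $o(1)$ tends to zero as $\alpha\to\infty$ with $\gamma$ fixed, uniformly in everything else. Elsewhere, constants may depend on $\gamma,\alpha,k,L,x_0,v_*,\theta_*$, but not on time or on the initial time $s_0$ of Section 5.

\section{Basic identities for self-similar solutions}

Let $a>0$, let $b,d$ be as in \eqref{exp}, and put $\tau=T-t$ and $\xi=x/\tau^b$. The functions
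\begin{equation}\label{ss}
(v^s,u^s,\theta^s)=\big(\tau^{-d}V(\xi),\ \tau^{a/2}U(\xi),\ \tau^a\Theta(\xi)\big)
\end{equation}
solve \eqref{ns} if and only if, with $S=(\Theta^\alpha U'-\Theta)/V$,
\begin{equation}\label{prof}
b\xi V'+dV=U',\qquad b\xi U'-\frac a2U=S',\qquad
c(b\xi\Theta'-a\Theta)=SU'+k\Big(\frac{\Theta^\alpha\Theta'}V\Big)' .
\end{equation}
For $\xi>0$ write $\xi=e^{b\eta}$, and let a dot denote $d/d\eta=b\xi\,d/d\xi$. We use the dimensionless unknowns
\[
B=\frac{u^2}{c\theta},\qquad w=\frac{\tau v_t}v,\qquad j=\frac{\tau u_t}u,\qquad
g=\frac{\tau\sigma u_x}{c\theta},\qquad h=\frac{\tau\theta_t}\theta .
\]
They lead to the autonomous system
\begin{equation}\label{ode}
\begin{aligned}
\dot B&=B(2j-h),\\
\dot w&=w\big(m-(\alpha-1)h-w-1\big),\\
\dot j&=J\big(m-(\alpha-1)h-j\big),\\
\dot g&=BJj+g\big(m-\alpha(a+h)\big),\\
\dot h&=\frac{c^2BJ^2}{kwA}(h-g)-(a+h)\big(a+b-1-w+(\alpha+1)h\big),
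\end{aligned}
\end{equation}
where
\begin{equation}\label{JAm}
J=j+\frac a2,\qquad A=1+\frac{cg}w,\qquad m=\frac c{wA}\Big(BJj+g(1+w-h-a\alpha)\Big).
\end{equation}
The second and fourth equations give $\dot A=mA$. The system has the line of equilibria
\begin{equation}\label{eq}
B=0,\qquad w=d,\qquad j=a(\alpha-1),\qquad h=-a,\qquad g\ \text{arbitrary}.
\end{equation}
We call a solution \emph{regular at the center} if, near $\eta=-\infty$, it is a convergent power series in $e^{2b\eta}=\xi^2$ whose constant term is one of these equilibria. The first lemma recovers a profile from such a solution.

\begin{lemma}\label{recon}
Let a solution of \eqref{ode} be defined for all $\eta\in\mathbb R$, be regular at the center, and satisfy $B,w,J,A>0$. Then \eqref{prof} has a smooth solution on $\mathbb R$, with $V,\Theta$ even and positive and $U$ odd, such that for $\xi>0$
\begin{equation}\label{logs}
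\dot\Theta=(a+h)\Theta,\qquad \dot V=(w-d)V,\qquad \dot U=JU .
\end{equation}
\end{lemma}

\begin{proof}
Define positive functions on $\xi>0$ by \eqref{logs}. Then $U'=JU/(b\xi)$, so
\[
\frac{d}{d\eta}\log U'=m-(\alpha-1)(a+h).
\]
Hence $U^2/(c\Theta)$, $U'/V$ and $\Theta^{\alpha-1}U'$ have the same logarithmic derivatives as $B$, $w$ and $A$. Since $\alpha\ne\frac12$, the three constant factors in $\Theta,V,U$ can be chosen so that
\[
U^2=cB\Theta,\qquad U'=wV,\qquad \Theta^{\alpha-1}U'=A .
\]
The second relation is the first equation of \eqref{prof}. Next, $S=\Theta(A-1)/V=cg\Theta/U'$. The equation for $g$ gives $\dot S=c\Theta BJj/U'=b\xi jU$, which is the second equation of \eqref{prof}. Finally,
\[
\Big(\frac{\Theta^\alpha\Theta'}V\Big)'=\frac{\Theta^{\alpha+1}}{b^2\xi^2V}\Big[\dot h+(a+h)\big(a+b-1-w+(\alpha+1)h\big)\Big],
\qquad \frac{\Theta^\alpha}{b^2\xi^2V}=\frac{wA}{cBJ^2}.
\]
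So the equation for $h$ says $k(\Theta^\alpha\Theta'/V)'=c(h-g)\Theta$, which is the third equation of \eqref{prof}.

At the equilibria \eqref{eq} we have $a+h=w-d=0$ and $J=b$. Thus $\Theta$, $V$ and $U/\xi$ are positive analytic functions of $\xi^2$ near $0$, and we extend by parity.
\end{proof}

Where $g,j>0$ we use the further quantities
\begin{equation}\label{defs}
\begin{gathered}
n=h-g,\qquad E=BJ-a-g,\qquad r=\frac jw,\qquad Q=\frac{(a+E)j}{g},\qquad X=Q-a\alpha+1,\\
N=X+j+w-h,\qquad \chi=\frac{a(A-1)}{2j}=\frac{ac(a+E)}{2wQ},\qquad
\Phi=1-\frac a2-\frac{a(\alpha-1)h}{2j}.
\end{gathered}
\end{equation}
The definitions of $n$ and $E$ are used everywhere. Note that
\[
\frac c\alpha(\theta^\alpha)_x-u=u\Big(\frac{A(a+h)}{BJ}-1\Big).
\]
When $A\approx1$ and $n\approx0$, the right side is approximately $-uE/(BJ)$. Thus $E$ measures the defect in the representation that comes from \eqref{rep}.

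\begin{lemma}
Wherever $w,j,g,A,a+E>0$, we have
\begin{align}
\frac d{d\eta}\log\frac gw&=N,\qquad m=\frac{A-1}AN,\label{N}\\
\dot E&=(a+E)(m-\alpha n)-\alpha gE,\label{E}\\
\dot r/r&=w(1-r)+\Phi+\chi N/A,\label{r}\\
\dot X/Q&=\frac{(\chi-1)N}A+w-j+\Phi-\frac{\alpha gE}{a+E}-\alpha n .\label{X}
\end{align}
\end{lemma}

\begin{proof}
Since $BJj/g=Q+j$, the bracket in \eqref{JAm} equals $gN$. Together with $\dot A=mA$ and $A-1=cg/w$, this gives \eqref{N}. Subtracting the equation for $g$ from $\frac d{d\eta}(BJ)=BJ(j+m-\alpha h)$ gives \eqref{E}. The equations for $j$ and $w$ give
\[
\dot r/r=1+w-j+\frac a{2j}\big(m-(\alpha-1)h-j\big),
\]
which is \eqref{r}. Finally, $Q=(a+E)\,r\,w/g$ and $m-N=-N/A$, so \eqref{X} follows from the other three identities.
\end{proof}

\section{Existence and uniform bounds of the profile}

In this section $\alpha$ is large and $0<k\le\alpha^{-9}$. We set
\[
\delta=\alpha^{-2/3},\qquad \hat k=\frac{k\alpha}{c^2}\le\alpha^{-7},\qquad \hat B=\alpha B,\qquad
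\nu_1=\frac{\alpha n}{\hat k^{3/4}w}.
\]
The shooting parameters $(a,\nu)$ range over $\mathcal R=[1-\delta,1+\delta]\times[-1,1]$.

We use the following classical fact; see, for example, \cite{CFL}. Suppose that an analytic vector field has an equilibrium with a simple eigenvalue $\lambda>0$, and that all other eigenvalues have smaller real part. Then each eigenvector for $\lambda$ is the first coefficient of a unique solution given by a convergent power series in $e^{\lambda\eta}$ about the equilibrium. This solution depends analytically on parameters.

We begin near the center.

\begin{lemma}\label{inner}
There is an absolute constant $\zeta_0$ such that, for large $\alpha$, the following holds. For each $(a,\nu)\in\mathcal R$ there is a solution of \eqref{ode}, regular at the center and continuous in $(a,\nu)$, with $\hat B=\hat k$ and $\nu_1=\nu$ at $\eta=0$. It satisfies $B,w,J,A>0$ for $\eta\le0$.

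For $\eta\ge0$, as long as $|\nu_1|\le1$ and $\hat B\le\zeta_0^2$, the solution exists, these four quantities stay positive, $\dot B/B$ has a positive lower bound, and $\nu_1\dot\nu_1>0$ whenever $|\nu_1|=1$. If $\hat B$ reaches $\zeta_0^2$ in this way, then at that moment
\begin{equation}\label{entry}
1\le w\le10^{-3}\alpha,\qquad g>0,\qquad |X|\le3w,\qquad r=1+o(1),\qquad E=O(1/\alpha).
\end{equation}
\end{lemma}

\begin{proof}
Put $(\hat w,\hat j,\hat J)=(w,j,J)/\alpha$, $\ Y=(\hat w,\hat j,g)$ and $D=\alpha^{-1}d/d\eta$. The first four equations of \eqref{ode} form a system for $(\hat B,Y)$ in which $h=g+n$. It is analytic in $(\hat B,Y,n,a,1/\alpha)$ up to $1/\alpha=0$, where it reads
\begin{equation}\label{lim}
D\hat B=2\hat j\hat B,\quad D\hat w=-\hat w(h+\hat w),\quad D\hat j=-\hat j(h+\hat j),\quad
Dg=\hat B\hat j^2-g(a+h).
\end{equation}
The fifth equation becomes
\begin{equation}\label{n}
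Dn=\frac{M\hat J^2}{\hat wA}\,n+\Psi,\qquad M=\hat B/\hat k .
\end{equation}
Here $\Psi$ is analytic in the same variables and independent of $k$. At $1/\alpha=0$ it equals $-\hat B\hat j^2-(a+h)(a-\hat w+n)$.

Let $Y_*=(d/\alpha,\,a-a/\alpha,\,-a)$. Both $\Psi$ and $D\hat w$ vanish at $(\hat B,Y,n)=(0,Y_*,0)$, and the gradient of $\Psi$ in $(Y,n)$ there is $O(1/\alpha)$. Hence, on fixed compact sets with $\hat w>0$,
\begin{equation}\label{Psi}
|\Psi|+|nD\log\hat w|\le C\big(\hat B+\Delta/\alpha+\Delta^2\big),\qquad \Delta=|Y-Y_*|+|n| .
\end{equation}

\emph{Step 1: the orbit without conduction.} Set $n=0$ in the first four equations. At $1/\alpha=0$, the equilibrium $(0,Y_*)$ has eigenvalues $2a,a,-a,-a$. The largest one gives an orbit $Y=Y^0(\hat B)$, analytic in $(\hat B,a,1/\alpha)$. At $1/\alpha=0$ this orbit is
\begin{equation}\label{dawson}
\hat B=\zeta^2,\quad \hat w=\hat j=\frac{aF(\zeta)}\zeta,\quad g=a\big(\zeta F(\zeta)-1\big),\qquad
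F(\zeta)=e^{-\zeta^2/2}\int_0^\zeta e^{y^2/2}dy,
\end{equation}
with $D\zeta=aF$. One checks this in \eqref{lim} using $F'=1-\zeta F$.

Along \eqref{dawson} we have $E=0$ and $r=1$, and the limiting value of $X/w$ is $(\zeta F-1)^{-1}-\zeta/F$. Since $F=\zeta^{-1}+\zeta^{-3}+3\zeta^{-5}+O(\zeta^{-7})$, this value tends to $-2$ as $\zeta\to\infty$. Fix $\zeta_0$ so large that its modulus at $\zeta_0$ is less than $3$, and that $\zeta_0F(\zeta_0)>1$ and $F(\zeta_0)/\zeta_0<10^{-3}$. For large $\alpha$, the orbit $Y^0$ is defined on $[0,\zeta_0^2]$ and differs from \eqref{dawson} by $O(1/\alpha)$. It also satisfies $|Y^0-Y_*|\le C\hat B$.

\emph{Step 2: the range $M\le1$.} In the variables $(M,Y,n)$, the full system is also analytic in $\hat k$ up to $\hat k=0$. Parametrize the equilibria \eqref{eq} by their value $n_0$ of $n$. For $1/\alpha=\hat k=n_0=0$ the eigenvalues are $2a,a,0,-a,-a$. For nearby parameters the largest is exactly $2b/\alpha$, and it comes from the equation for $M$. So we obtain solutions with $M>0$ that are regular at the center and analytic in $(a,1/\alpha,\hat k,n_0)$.

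If $\hat k=n_0=0$, this solution has $(Y,n)\equiv(Y_*,0)$. Therefore $\Delta\le C(|n_0|+\hat k)$ for $M\le1$. If also $1/\alpha=0$, then \eqref{n} and \eqref{Psi} give $\partial n/\partial n_0=e^{M/2}$. By the implicit function theorem there is $n_0=O(\hat k^{3/4})$, continuous in $(a,\nu)$, for which $n/\hat w=\nu\hat k^{3/4}$ at $M=1$. We translate $\eta$ so that this happens at $\eta=0$.

\emph{Step 3: the range $M\ge1$.} Use $\log\hat B$ as the independent variable. At the equilibrium and $1/\alpha=0$, the linearization in $Y$ now has eigenvalues $\pm\frac12$. In a suitable Euclidean norm, and in a fixed neighborhood of the equilibrium, we therefore have
\[
\frac{d|Y-Y^0|}{d\log\hat B}\le\frac35|Y-Y^0|+C|n| .
\]
While $|\nu_1|\le1$ we have $|n|\le C\hat k^{3/4}$, and so
\begin{equation}\label{close}
|Y-Y^0(\hat B)|\le C\hat k^{3/4}M^{3/5}\le C\hat k^{3/20}\le C/\alpha .
\end{equation}
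This holds until $\hat B$ reaches a fixed small number. Gronwall's inequality on the remaining fixed interval extends it to $\hat B\le\zeta_0^2$. The positivity statements, the lower bound on $\dot B/B$, and \eqref{entry} now follow from Step 1.

Finally, $\Delta\le C(\hat B+\hat k^{3/4}M^{3/5})$ and $\hat B=\hat kM$. So the right side of \eqref{Psi} is $o(1)\hat k^{3/4}M$, and
\[
D\nu_1=M\Big(\frac{\hat J^2}{\hat wA}\nu_1+o(1)\Big).
\]
This has the sign of $\nu_1$ when $|\nu_1|=1$.
\end{proof}

To continue the solution, we record some consequences of the conditions
\begin{equation}\label{boot}
0<w\le10^{-3}\alpha,\quad |X|\le\alpha/50,\quad |\log r|\le\tfrac12,\quad |E|\le\alpha^{-3/4},\quad|\nu_1|\le1 .
\end{equation}
Since $Q=a\alpha-1+X$, $\ g=(a+E)rw/Q$ and $\alpha|n|\le w/\alpha$, they imply
\begin{equation}\label{sizes}
\begin{gathered}
0.9\alpha\le Q\le1.1\alpha,\qquad 0<\alpha g,\ \alpha h\le2w,\qquad 0<A-1=O(1/\alpha),\\
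m=O(|N|/\alpha),\qquad \chi=O\big(1/(\alpha w)\big),\qquad \Phi=1-a+O\big(\alpha^{-3/4}+|X|/\alpha\big).
\end{gathered}
\end{equation}
The last term in \eqref{E} has a good sign, so we also get
\begin{equation}\label{Ebd}
\frac{d|E|}{d\eta}\le\frac C\alpha\big(|N|+w\big).
\end{equation}
The next lemma treats the intermediate range of $w$.

\begin{lemma}\label{middle}
Start from \eqref{entry}. As long as $|\nu_1|\le1$ and $w\ge\alpha^{-3/4}$, we have
\begin{equation}\label{mid}
\dot w\le-w/2,\qquad |X|\le10(w+\delta),\qquad r=1+o(1),\qquad E=O(\alpha^{-1}\log\alpha).
\end{equation}
\end{lemma}

\begin{proof}
We argue by continuity, assuming \eqref{boot} and $|X|\le10(w+\delta)$. Then $N=O(w+\delta)$, and the equation for $w$ gives
\[
\tfrac12(1+w)\le-\dot w/w\le4(1+w).
\]
Thus $w$ decreases, and $\int(1+w)\,d\eta\le4\log\alpha$ over the range considered. The bound on $E$ follows from \eqref{Ebd}.

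Next, $\chi N=O(\alpha^{-1}+\delta\alpha^{-1/4})=o(\delta)$. So \eqref{r} becomes
\[
\frac d{d\eta}\log r=w(1-r)+O(\delta+w/\alpha).
\]
The first term decreases $|\log r|$, and the integral of the second is $o(1)$. Hence $r=1+o(1)$.

Finally, \eqref{X} and \eqref{sizes} give
\[
\dot X=Q\big[-X-2j+1-a+o(w+\delta)\big].
\]
If $|X|=10(w+\delta)$, then $\frac d{d\eta}|X|\le-5\alpha(w+\delta)$, whereas $10\dot w\ge-40w(1+w)\ge-\alpha w$. So $|X|$ cannot reach $10(w+\delta)$ from below. All the assumed bounds on $w,X,r,E$ therefore persist.
\end{proof}

For $w\le\alpha^{-3/4}$ we define
\[
\Lambda=\frac{ac(a+E)}{2(a\alpha-1)w},\qquad \nu_2=\alpha^{1/8}(1+\Lambda)X .
\]
The equation for $X$ changes from attracting to repelling at $\Lambda=1$. We now follow the solution through this point.

\begin{lemma}\label{outer}
Suppose that $w$ reaches $\alpha^{-3/4}$ with $|\nu_1|\le1$ up to then. At that moment $|\nu_2|<1$. Afterwards, as long as $|\nu_1|,|\nu_2|\le1$:
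\begin{itemize}
\item[(a)] the conditions \eqref{boot} hold, and $\dot w/w=-1+o(1)$;
\item[(b)] $\nu_2\dot\nu_2>0$ whenever $|\nu_2|=1$;
\item[(c)] $\nu_2\ne-1$ if $a=1-\delta$, and $\nu_2\ne1$ if $a=1+\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Initially $|X|\le20\delta$ and $\Lambda\asymp\alpha^{-1/4}$, so $|\nu_2|<1$. Assume \eqref{boot}. Then $N=X+O(w)=o(1)$, and hence
\[
\dot w/w=-1+o(1),\qquad \dot\Lambda/\Lambda=1+o(1).
\]
It follows that
\[
\int\big(|N|+w\big)d\eta\le\int\Big(\frac{\alpha^{-1/8}}{1+\Lambda}+Cw\Big)d\eta\le C\alpha^{-1/8}\log\alpha=o(1).
\]
By \eqref{Ebd}, we still have $E=O(\alpha^{-1}\log\alpha)$. By \eqref{N}, $\log(g/w)$ changes by $o(1)$. Since $r=Qg/((a+E)w)$, we still have $r=1+o(1)$. This proves (a) by continuity.

We have $\chi=\Lambda(1-X/Q)$, $\ \Lambda X^2\le1$ and $\chi w=O(1/\alpha)$. Therefore $(\chi-1)N=(\Lambda-1)X+O(\alpha^{-3/4})$, and \eqref{X} takes the form
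\begin{equation}\label{turn}
\dot X=\frac QA\big[(\Lambda-1)X+\Gamma\big],\qquad \frac QA=\alpha(1+o(1)),\qquad \Gamma=1-a+O(\alpha^{-3/4}).
\end{equation}
In particular, $|\Gamma|\le2\delta$.

While $\Lambda\le1-\alpha^{-1/2}$, equation \eqref{turn} preserves the bound $|X|\le2\delta\alpha^{1/2}=2\alpha^{-1/6}$. The stretch $|\Lambda-1|\le\alpha^{-1/2}$ has length at most $3\alpha^{-1/2}$ in $\eta$. On it, $\frac d{d\eta}|X|\le2\alpha^{1/2}|X|+4\alpha\delta$, so $|X|\le C\alpha^{-1/6}$. Hence $|\nu_2|=1$ is possible only when $\Lambda>1+\alpha^{-1/2}$. In that case
\[
(\Lambda-1)|X|=\frac{\Lambda-1}{\Lambda+1}\,\alpha^{-1/8}\ge\frac13\alpha^{-5/8}>2\delta .
\]
So $|X|$ and $\Lambda$ both have positive derivative, which proves (b).

If $a=1-\delta$, then $\Gamma\ge\delta/2$. By \eqref{turn}, $\dot X\ge\alpha\delta/4$ while $X\le0$ and $\Lambda\le1$. Thus $X$ becomes positive within an $\eta$-interval of length $O(1/\alpha)$, during which $\Lambda=o(1)$. It stays positive, because $\dot X>0$ at $X=0$. The case $a=1+\delta$ is symmetric, and (c) follows.
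\end{proof}

We can now choose the two parameters.

\begin{lemma}\label{shoot}
For large $\alpha$ there is $(a,\nu)\in\mathcal R$ whose solution exists for all $\eta$, satisfies $|\nu_1|<1$ for $\eta\ge0$, and satisfies $|\nu_2|<1$ once $w\le\alpha^{-3/4}$.
\end{lemma}

\begin{proof}
We first show that $\nu_1\dot\nu_1>0$ at $|\nu_1|=1$ also in the ranges of Lemmas \ref{middle} and \ref{outer}. There $g,h,m=O(1)$ and $w,j=O(\alpha)$. Also $BJ=a+g+E\in[\frac12,2]$, $\ J\ge a/2$ and $A\le2$. By \eqref{ode},
\[
\dot n-\frac{\dot w}wn=\frac{BJ^2}{A}\,\hat k^{-1/4}\nu_1+O(\alpha).
\]
Since $\hat k^{-1/4}\ge\alpha^{7/4}$, the claim follows.

Define the exit time as the first $\eta\ge0$ at which either $|\nu_1|=1$, or $w\le\alpha^{-3/4}$ and $|\nu_2|=1$. By the preceding lemmas, the solution can be continued up to this time. Suppose that it is finite for all $(a,\nu)\in\mathcal R$. Every exit is transversal, and $|\nu_2|<1$ when $w=\alpha^{-3/4}$. Hence the exit time and the exit point are continuous on $\mathcal R$.

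Let $\mathcal C_i^\pm$ be the closed set of parameters that exit through $\nu_i=\pm1$. These four sets cover $\mathcal R$, and $\mathcal C_1^\pm$ contains the side $\nu=\pm1$. Add the side $a=1\mp\delta$ to $\mathcal C_2^\pm$. By Lemma \ref{outer}(c), we still have $\mathcal C_i^+\cap\mathcal C_i^-=\emptyset$ for $i=1,2$. The function
\[
\operatorname{dist}(\cdot,\mathcal C_i^-)-\operatorname{dist}(\cdot,\mathcal C_i^+)
\]
is positive on $\mathcal C_i^+$ and negative on $\mathcal C_i^-$. By the Poincar\'e--Miranda theorem, these two functions have a common zero in $\mathcal R$. That point belongs to none of the four sets, a contradiction.
\end{proof}

This determines $\alpha_0$. From now on $\alpha\ge\alpha_0$, $k$ and $a$ are fixed, and $(V,U,\Theta)$ is the profile given by Lemmas \ref{shoot} and \ref{recon}. It remains to describe its behavior at infinity.

\begin{lemma}\label{symbol}
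With $\langle\xi\rangle=(1+\xi^2)^{1/2}$, we have $V\asymp\langle\xi\rangle^{-d/b}$ and $\Theta\asymp\langle\xi\rangle^{a/b}$. For every $l\ge0$,
\[
|V^{(l)}|\le C_l\langle\xi\rangle^{-d/b-l},\qquad |U^{(l)}|\le C_l\langle\xi\rangle^{a/(2b)-l},\qquad
|\Theta^{(l)}|\le C_l\langle\xi\rangle^{a/b-l}.
\]
\end{lemma}

\begin{proof}
As $\eta\to\infty$, the bound $|\nu_2|\le1$ gives $X=O(w)$. By \eqref{boot} and \eqref{sizes}, also $j,h,m=O(w)$. Since $w$ decays exponentially and $\dot w/w=-1+O(w)$, we get $w\asymp e^{-\eta}=\xi^{-1/b}$. Integrating \eqref{logs} proves the assertions for $l=0$.

Now consider \eqref{ss} on the set $\frac12\le x\le2$, $\ 0<\tau\le2$. There $w,j,h=O(\tau)$. Hence $\log v^s$, $u^s$ and $\log\theta^s$ are bounded and Lipschitz in $(t,x)$.

We use the interior Schauder estimate for a uniformly parabolic equation $f_t=(a_1f_x+G_1)_x+G_2$ \cite[Chapter IV]{Lieb}. It says that if $a_1,G_1$ are H\"older continuous and $f,G_2$ are bounded, then $f_x$ is H\"older continuous on smaller cylinders, uniformly up to the final time.

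Suppose that the $x$-derivatives of $(v^s,u^s,\theta^s)$ of order at most $l$ are H\"older continuous. Differentiate the momentum equation $l$ times and apply this estimate. It shows that $\partial_x^{l+1}u^s$ is H\"older continuous. The energy equation then gives the same for $\partial_x^{l+1}\theta^s$. The identity $bxv^s_x=\tau u^s_x-dv^s$ gives it for $\partial_x^{l+1}v^s$.

By induction, all $x$-derivatives are bounded at $x=1$, uniformly for $0<\tau\le1$. Taking $\xi=\tau^{-b}$ and using parity completes the proof.
\end{proof}

\section{Weighted energy estimates}

We now prepare the passage to the conditions \eqref{bc}. We work on $\mathbb R$ if $L=\infty$, and on $\mathbb R/2L\mathbb Z$ otherwise. All solutions have $v,\theta$ even and $u$ odd. In the periodic case this gives $u=\theta_x=0$ at $x=\pm L$.

Let $0\le\varphi\le1$ be smooth and even, with $\varphi=1$ for $|x|\le2x_0$ and $\varphi=0$ for $|x|\ge3x_0$. For $0<\tau\le1$ define
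\begin{gather*}
(\bar v,\bar u,\bar\theta)=\varphi\,(v^s,u^s,\theta^s)+(1-\varphi)(v_*,0,\theta_*),\qquad
\ell=\big(\tau^{2b}+\varphi x^2+1-\varphi\big)^{1/2},\\
\cT=\ell^{1/b},\qquad \omega=\tau/\cT\in(0,1],\qquad Z=\ell\,\partial_x,\qquad dz=dx/\ell,\qquad s=-\log\tau .
\end{gather*}
We also allow the \emph{untruncated case} $\varphi\equiv1$ on $\mathbb R$. The derivative $\partial_s=\tau\partial_t$ is taken at fixed $x$, so
\begin{equation}\label{comm}
\partial_s\log\ell=-b\omega^{2b},\qquad \partial_s\log\omega=-1+\omega^{2b},\qquad [\partial_s,Z]=-b\omega^{2b}Z .
\end{equation}
Let $\cB$ be the class of functions $f$ for which every $Z^lf$, $l\ge0$, is bounded uniformly in $(\tau,x)$. It contains $\ell_x$ and all nonnegative powers of $\omega$.

Put $q=(\cT^dv,\ \cT^{-a/2}u,\ \cT^{-a}\theta)$ and $Z_\lambda=Z+\lambda\ell_x/b$. Since $\partial_x(\cT^\lambda f)=\cT^{\lambda-b}Z_\lambda f$, the system \eqref{ns} becomes
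\begin{equation}\label{q}
\begin{aligned}
\partial_sq_1&=-d\,\omega^{2b}q_1+\omega Z_{a/2}q_2,\\
\partial_sq_2&=\tfrac a2\,\omega^{2b}q_2+\omega Z_{a+d}\Sigma,\qquad \Sigma=\big(q_3^\alpha Z_{a/2}q_2-q_3\big)/q_1,\\
\partial_sq_3&=a\,\omega^{2b}q_3+\frac\omega c\Big[\Sigma Z_{a/2}q_2+kZ_{d+3a/2}\big(q_3^\alpha Z_aq_3/q_1\big)\Big].
\end{aligned}
\end{equation}
Let $\bar q$ correspond to $(\bar v,\bar u,\bar\theta)$. By Lemma \ref{symbol}, its components lie in $\cB$, and $\bar q_1,\bar q_3$ have positive lower bounds. The difference $\phi=q-\bar q$ satisfies
\begin{equation}\label{pert}
\partial_s\phi=\omega(\cM\phi+f),\qquad f=\cN(\phi)+f^0 .
\end{equation}
The terms have the following structure.
\begin{itemize}
\item The linear operator $\cM$ has coefficients in $\cB$. Its first component is $Z\phi_2$ plus terms of order zero. For $i=2,3$, its $i$-th component is $a_iZ^2\phi_i$ plus terms of order at most one, where $a_2=\bar q_3^\alpha/\bar q_1$ and $a_3=ka_2/c$.

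\item We have $\cN_1=0$, and $\cN_i=G_i(\phi,Z\phi)+H_i(\phi)Z^2\phi_i$ for $i=2,3$. The functions $G_i$ and $H_i$ are smooth near zero, with dependence on $(\tau,x)$ of class $\cB$. They vanish to second and first order, respectively.

\item The truncation error $f^0$ lies in $\cB$. It is supported in $2x_0\le|x|\le3x_0$, where $\omega\le C\tau$.
\end{itemize}

For an integer $K\geq 3$ define
\begin{gather*}
\cE_i=\int\omega^i\big(|\phi|^2+|Z^K\phi|^2\big)dz,\qquad
\cD_i=\int\omega^i|Z^{K+1}(\phi_2,\phi_3)|^2dz,\\
[f]_i^2=\int\omega^i\Big(|Z^Kf_1|^2+\sum_{l<K}|Z^lf|^2\Big)dz .
\end{gather*}
Since $|Z\omega|\le C\omega$, interpolation on $z$-intervals of length comparable to one gives, for $l<l'$ and $\epsilon>0$,
\begin{equation}\label{interp}
\int\omega^i|Z^l\phi|^2dz\le\epsilon\int\omega^i|Z^{l'}\phi|^2dz+C(\epsilon,l')\int\omega^i|\phi|^2dz .
\end{equation}
We start with the linear estimate.

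\begin{lemma}\label{linear}
There is $K_0\ge3$ such that, for each $K\ge K_0$, smooth solutions of $\partial_s\phi=\omega(\cM\phi+f)$ with finite norms satisfy
\begin{align}
\frac{d\cE_0}{ds}+c_1\cD_1&\le C\cE_1+C[f]_1^2,\label{L0}\\
\frac{d\cE_1}{ds}+\frac12\cE_1+c_1\cD_2&\le C\int\omega^2|\phi|^2dz+C[f]_2^2,\label{L1}
\end{align}
with $c_1>0$. This holds for any $f$, in both the truncated and the untruncated case.
\end{lemma}

\begin{proof}
Let $\mathcal O$ denote any term bounded by $C_K\big(|Z^K(\phi_2,\phi_3)|+\sum_{l<K}|Z^l\phi|\big)$. By \eqref{comm} and the form of $\cM$,
\begin{align*}
\partial_sZ^K\phi&=Z^K\big(\omega(\cM\phi+f)\big)-Kb\,\omega^{2b}Z^K\phi+\omega\mathcal O,\\
Z^K\big(\omega(\cM\phi)_1\big)&=\omega\big(Z^{K+1}\phi_2+e_1Z^K\phi_1+\mathcal O\big),\\
Z^{K-1}\big(\omega(\cM\phi)_l\big)&=\omega\big(a_lZ^{K+1}\phi_l+e_lZ^K\phi_1+\mathcal O\big),\qquad l=2,3 .
\end{align*}
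The bounded functions $e_1,e_2,e_3$ do not depend on $K$.

Differentiate $\cE_i$ for $i=0,1$. By \eqref{comm}, the logarithmic derivative of the measure $\omega^idz$ is $-i+(i+b)\omega^{2b}$. In the top-order terms of the second and third components, integrate by parts once. This produces the dissipation $\cD_{i+1}$, since $a_2,a_3$ have positive lower bounds. Apply Young's inequality, and estimate the squares of the terms $\mathcal O$ by \eqref{interp}. We obtain
\[
\frac{d\cE_i}{ds}+i\cE_i+c_1\cD_{i+1}\le\int\omega^i\big(C_0\omega-2Kb\,\omega^{2b}\big)|Z^K\phi|^2dz
+C_K\int\omega^{i+1}|\phi|^2dz+C_K[f]_{i+1}^2,
\]
with $C_0$ independent of $K$. For large $K$ we have $C_0\omega-2Kb\,\omega^{2b}\le\frac12$ on $(0,1]$, which gives \eqref{L1}. Dropping the negative term when $i=0$ gives \eqref{L0}.
\end{proof}

From now on $\cE_i$ is taken with $K=K_0+2$. The nonlinear terms can be absorbed by the dissipation.

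\begin{lemma}\label{nonlinear}
There is $\epsilon_0>0$ such that, while $\cE_0\le\epsilon_0$, solutions of \eqref{pert} satisfy $q_1\ge\bar q_1/2$, $\ q_3\ge\bar q_3/2$, and
\begin{equation}\label{NL}
\frac{d\cE_0}{ds}\le C\cE_1+C\tau,\qquad
\frac{d\cE_1}{ds}+\frac14\cE_1\le C\int\omega^2|\phi|^2dz+C\tau .
\end{equation}
\end{lemma}

\begin{proof}
The lower bounds follow from $\|\phi\|_{L^\infty}^2\le C\cE_0$. On a $z$-interval $I$ of length comparable to one, the product and composition rules give
\begin{equation}\label{alg}
\begin{aligned}
\|\cN\|_{H^{K-1}(I)}&\le C\cE_0^{1/2}\big(\|\phi\|_{H^K(I)}+\|Z^{K+1}(\phi_2,\phi_3)\|_{L^2(I)}\big),\\
\|\cN\|_{H^{K-2}(I)}&\le C\cE_0^{1/2}\|\phi\|_{H^K(I)} .
\end{aligned}
\end{equation}
Summing with weights and using $\cN_1=0$, we find $[\cN]_i^2\le C\cE_0(\cE_i+\cD_i)$. Also $[f^0]_i^2\le C\tau$ for $i=1,2$, and $\cE_2\le\cE_1$. Insert these bounds in Lemma \ref{linear} and take $\epsilon_0$ small.
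\end{proof}

In the untruncated case we may take $z=\operatorname{arcsinh}\xi$. Then $Z=\partial_z$ and $\omega=(\cosh z)^{-1/b}$, and the coefficients of $\cM$ depend only on $z$. In the coordinates $(s,z)$ the linearized equation is autonomous:
\[
\frac{d\psi}{ds}=\cL\psi,\qquad \cL=-b\tanh z\,\partial_z+\omega\cM .
\]
Let $\bH$ be the Hilbert space of $\psi=(\psi_1,\psi_2,\psi_3)$ with $\psi_1,\psi_3$ even, $\psi_2$ odd, and
\[
\|\psi\|_{\bH}^2=\int_{\mathbb R}\omega\big(|\psi|^2+|\partial_z^{K_0}\psi|^2\big)dz<\infty .
\]
The last lemma of this section shows that only finitely many directions fail to decay.

\begin{lemma}\label{split}
The linearized equation defines a strongly continuous semigroup $e^{s\cL}$ on $\bH$. There are $0<\lambda\le\frac1{16}$, a finite-rank projection $\Pi$ commuting with the semigroup, and an inner product on $\Pi\bH$ with norm $|\cdot|_*$, such that
\[
\|e^{s\cL}(1-\Pi)\|\le Ce^{-2\lambda s},\qquad
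(\cL\psi,\psi)_*\ge-\frac\lambda2|\psi|_*^2\quad\text{for }\psi\in\Pi\bH .
\]
\end{lemma}

\begin{proof}
The operator $\cL+\epsilon\partial_z^2$ gives a uniformly parabolic system with diagonal principal part and coefficients bounded with all derivatives. This remains true after conjugation by $\omega^{1/2}$. The added term contributes at most $C\epsilon\cE_1$ to \eqref{L1}, for every $K\ge K_0$. Letting $\epsilon\to0$, we obtain solutions in all the weighted Sobolev spaces for $C_c^\infty$ data. Estimate \eqref{L1} gives uniqueness and, by density, a strongly continuous semigroup on $\bH$. It also gives
\[
\|e^{s\cL}\psi\|_{\bH}^2\le e^{-s/2}\|\psi\|_{\bH}^2+C\int_0^s\!\!\int\omega^2|e^{s'\cL}\psi|^2dz\,ds' .
\]
Since $\omega\to0$ at infinity, $\bH$ embeds compactly in $L^2(\omega^2dz)$. By dominated convergence, the last term tends to zero along weakly null sequences. So the essential norm of $e^{s\cL}$ is at most $e^{-s/4}$, and the semigroup is quasi-compact.

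For a quasi-compact semigroup, the spectrum of the generator in the closed right half-plane consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover, the semigroup decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}. Let $\Pi$ be the projection for these eigenvalues, and choose $\lambda$ small. The inner product is obtained from the Jordan form of $\cL$ on $\Pi\bH$.
\end{proof}

\section{Formation of vacuum}

We use the standard local theory for \eqref{ns} on the line or the circle \cite{Kaw,Serre}. Let the data differ from the constant state by a function in every $H^l$, and let $v_0,\theta_0$ have positive lower bounds. Then there is a unique maximal solution with the same regularity and positive $v,\theta$. On compact time intervals it depends continuously on the data in these spaces. It can be continued as long as the $H^3$ norm of its difference from the constant state and $\sup(1/v+1/\theta)$ stay bounded. Uniqueness preserves the parity.

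By density, choose a finite-dimensional space $\mathcal V\subset C_c^\infty\cap\bH$ that $\Pi$ maps isomorphically onto $\Pi\bH$. Let $s_0$ be large and put $T=e^{-s_0}$. At $s=s_0$, that is, at $t=0$, we prescribe
\begin{equation}\label{data}
\phi=\psi_0\big(\operatorname{arcsinh}(x/T^b)\big),\qquad \psi_0\in\mathcal V,\qquad |\Pi\psi_0|_*\le e^{-\lambda s_0}.
\end{equation}
For large $s_0$, this perturbation is supported in $|x|<x_0$ and has $\cE_0(s_0)\le Ce^{-2\lambda s_0}$. The resulting data are smooth, have $v_0,\theta_0>0$, and equal $(v_*,0,\theta_*)$ for $|x|\ge3x_0$.

Let $\varphi_0(x)$ be an even cut-off, equal to one for $|x|\le x_0$ and supported in $|x|\le2x_0$. On its support the truncated and untruncated objects agree. Regard $\psi=\varphi_0\phi$ as a function of $(s,z)$. Then
\[
\frac{d\psi}{ds}=\cL\psi+G,\qquad G=\omega\big(\varphi_0\cN+[\varphi_0,\cM]\phi\big),\qquad \psi(s_0)=\psi_0 .
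\]
Since $\omega\le C\tau$ for $|x|\ge x_0$, the second bound in \eqref{alg} gives, for $\cE_0\le\epsilon_0$,
\begin{equation}\label{G}
\|G\|_{\bH}\le C\big(\cE_0^{1/2}+\tau\big)\cE_1^{1/2},\qquad
\int\omega^2|\phi|^2dz\le\|\psi\|_{\bH}^2+C\tau\cE_1 .
\end{equation}
The next lemma shows that it suffices to control $\Pi\psi$.

\begin{lemma}\label{trap}
Let $s_0$ be sufficiently large. As long as $|\Pi\psi(s)|_*\le e^{-\lambda s}$, the solution with data \eqref{data} can be continued, and
\[
\cE_0(s)\le Ce^{-2\lambda s_0},\qquad \cE_1(s)\le Ce^{-2\lambda s},\qquad
\|G(s)\|_{\bH}\le Ce^{-\lambda s_0/2}e^{-\lambda s}.
\]
\end{lemma}

\begin{proof}
Consider an interval $[s_0,s_1]$ of existence on which, in addition, $\cE_0\le e^{-\lambda s_0}$. Put
\[
P=\sup_{[s_0,s_1]}e^{\lambda s}\cE_1(s)^{1/2}.
\]
By \eqref{G}, $\|G\|_{\bH}\le Ce^{-\lambda s_0/2}Pe^{-\lambda s}$. Duhamel's formula for $(1-\Pi)\psi$, Lemma \ref{split}, and the assumed bound on $\Pi\psi$ give
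\[
\|\psi(s)\|_{\bH}\le C\big(1+e^{-\lambda s_0/2}P\big)e^{-\lambda s}.
\]
Insert this and \eqref{G} in the second inequality of \eqref{NL}. Since $\tau=e^{-s}$ and $2\lambda<\frac14$, integration yields $P\le C(1+e^{-\lambda s_0/2}P)$. Thus $P\le C$ for large $s_0$.

The first inequality of \eqref{NL} now gives $\cE_0\le Ce^{-2\lambda s_0}$, which improves the additional assumption.On a bounded $s$-interval, $\ell$ is bounded above and below. So the bound on $\cE_0$ controls the $H^3$ norm of the solution and $\sup(1/v+1/\theta)$. The solution can therefore be continued.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We claim that, for some $\psi_0$ in the ball \eqref{data}, the inequality $|\Pi\psi(s)|_*<e^{-\lambda s}$ holds for all $s\ge s_0$. This is clear if $\Pi=0$.

Otherwise, suppose that every $\psi_0$ has a finite first time $s_1\ge s_0$ at which $|\Pi\psi|_*=e^{-\lambda s_1}$. By Lemmas \ref{split} and \ref{trap}, at that time
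\[
\frac d{ds}\big(e^{\lambda s}|\Pi\psi|_*\big)\ge\frac\lambda2-Ce^{-\lambda s_0/2}>0
\]
if $s_0$ is large. Hence $s_1$ depends continuously on $\psi_0$. The map
\[
e^{\lambda s_0}\Pi\psi_0\longmapsto e^{\lambda s_1}\Pi\psi(s_1)
\]
is then continuous from the unit ball of $\Pi\bH$ to its boundary, and it is the identity on the boundary. This contradicts Brouwer's theorem, and the claim follows.

For this $\psi_0$, Lemma \ref{trap} shows that the solution is smooth for all $s\ge s_0$, that is, for $0\le t<T$. It also gives $\|\phi\|_{L^\infty}\le Ce^{-\lambda s_0}$. Therefore
\[
v\asymp\cT^{-d},\qquad \theta\asymp\cT^a,\qquad |u|\le C\cT^{a/2}.
\]
Since $\cT\asymp T-t+\min\{|x|,1\}^{1/b}$, this is \eqref{rates}.
\end{proof}

\end{document}
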